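\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cat}{\mathcal{C}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}

\title{Stable cohomology of the Severi variety of plane curves}
\author{Claude}
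\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the rational cohomology of the Severi variety $\V_{d,g}$ of irreducible plane curves of degree $d$ and geometric genus $g$ is independent of $d$ and $g$, in any given range of degrees, once the genus and the number of nodes are both large. No other relation between $d$ and $g$ is required. The stable ring is the polynomial ring on the tautological classes. The proof combines a Lefschetz theorem for the locus of unions of lines with a finite generation theorem for the operations of attaching lines to a curve.
\end{abstract}

\section{Introduction and results}

The group $H^i(\mathcal{M}_g;\Q)$ does not depend on $g$ when $g$ is large with respect to $i$, by a theorem of Harer \cite{Har85}. Madsen and Weiss \cite{MW07} showed that the stable ring is $\Q[\kappa_1,\kappa_2,\dots]$, as Mumford had predicted. One would like to know what becomes of these theorems for curves with a special linear series. For pencils of degree $3$ the answer was found by Zheng \cite{Zhe21}: the stable cohomology of the trigonal locus exists and is tautological. Pencils of any fixed degree have since been treated by Landesman and Levy \cite{LL25} and by Bianchi \cite{Bia26}, following \cite{EVW16}.

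Here we answer the question for birational nets. Let $\V_{d,g}\subset|\OO_{\PP^2}(d)|$ be the \emph{Severi variety} of reduced irreducible complex plane curves of degree $d$ and geometric genus $g$. Its general member has
$$\delta=\binom{d-1}{2}-g$$
nodes. Its $H^0$ is the subject of the Severi problem, which Harris solved by proving that $\V_{d,g}$ is irreducible \cite{Har86}. Its divisor classes were studied by Diaz and Harris \cite{DH88b}.

The earlier stability theorems that we know concern the two ends of the range of possible genera. For $\delta=0$ the variety is the complement of a discriminant, and its stable cohomology was computed by Tommasi \cite{Tom14} with Vassiliev's method, which is also the method of \cite{Zhe21}. For $d$ large with respect to $2g$ one has Segal's theorem on spaces of holomorphic maps \cite{Seg79}, extended to varying curves by Ayala \cite{Aya08}. Most pairs $(d,g)$ lie in between. For them the hyperplane bundle is special, the curves fill a locus of large codimension in $\mathcal{M}_g$, and the double points need not impose independent conditions.

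We first consider the curves with a fixed intersection with a line.

\begin{prop}\label{intro-fixed}
For every $k$ there is an $N$ with the following property. If $g\geq N$ and $\delta\geq N$, the variety of curves in $\V_{d,g}$ through $d$ general points of a line has rational cohomology $\Q[\kappa_1,\kappa_2,\dots]$ in degrees $\leq k$.
\end{prop}

We then let the intersection vary and degenerate. Up to a homeomorphism, $\V_{d,g}$ is the moduli space of maps $f:C\to\PP^2$ from a smooth curve which are birational onto their image. Let $\pi$ be the universal curve and $h$ the class of a line. The tautological classes are
$$\kappa_{a,b}=\pi_*\big(c_1(\omega_\pi)^a\cdot f^*h^b\big)\in H^{2(a+b-1)}(\V_{d,g};\Q),$$
and we denote by
$$R=\Q[\kappa_{a,b}\mid a\geq0,\ 0\leq b\leq2,\ a+b\geq2]$$
the polynomial ring on these symbols. Our main result is the following.

\begin{teo}\label{main}
For every $k$ there is an $N$ such that the map
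$$R\longrightarrow H^\bullet(\V_{d,g};\Q)$$
is an isomorphism in degrees $\leq k$ for all $d$ and $g$ with $g\geq N$ and $\delta\geq N$.
\end{teo}

The ring $R$ has three generators in each positive even degree. Those of degree $2$ are the classes $A,B,C$ of \cite{DH88b}. Hence:

\begin{cor}
In the range of Theorem \ref{main}, the odd cohomology of $\V_{d,g}$ vanishes, the even cohomology is tautological, and the Betti numbers are the coefficients of $\prod_{i\geq1}(1-t^{2i})^{-3}$.
\end{cor}

We also obtain a form of Segal's theorem in which the degree is not compared with the genus. Let $S_g$ be a closed oriented surface of genus $g$.

\begin{cor}\label{segal}
For every $k$ there is an $N$ such that, for $g\geq2$ and $\delta\geq N$, the map from $\V_{d,g}$ to the homotopy quotient $\operatorname{Map}_d(S_g,\PP^2)/\!\!/\operatorname{Diff}^+(S_g)$ of the space of continuous maps is an isomorphism on rational cohomology in degrees $\leq k$.
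\end{cor}

\begin{rk}
Both hypotheses of Theorem \ref{main} are needed. For $g=0$ the class $\kappa_{2,0}$ vanishes, and for $\delta=0$ there is odd cohomology \cite{Tom14}. Our proof uses a noetherian argument and gives no explicit value of $N$. The theorem concerns all curves of geometric genus $g$; we do not compute the cohomology of the open subset of nodal curves.
\end{rk}

\begin{rk}
Degeneration to a union of lines is Severi's idea. In cohomological degree $0$, the Lefschetz theorem of section 3 amounts to the degeneration theorems of Harris \cite{Har86} and Shevchishin \cite{She02}. Lemma \ref{diaz} is a local version of Diaz's bound \cite{Dia84}, and its proof uses real normalized differentials in the manner of Grushevsky and Krichever \cite{GK09}. Lemma \ref{noeth} applies the Gr\"obner method of Sam and Snowden \cite{SS17}. Lemma \ref{transit} is an analogue of the comparison of conjugate stabilization maps for Hurwitz spaces in \cite{LL25} and \cite{Wen26}.
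\end{rk}

\subsection*{Outline}
Section 2 introduces a complex of sheaves whose stalks are the cohomology of Severi varieties, and the maps given by attaching lines. In section 3 we show that in low degrees this complex is controlled by arrangements in which few lines are in special position. In section 4 we deduce that homology is finitely generated under attaching lines. Proposition \ref{intro-fixed} is proved in section 5, and Theorem \ref{main} and Corollary \ref{segal} in section 6.

\section{Notation and preliminary lemmas}

Homology and cohomology have rational coefficients. From now on $\delta$ denotes the total $\delta$-invariant of a reduced curve, which may be reducible.

\subsection{Standard facts}\label{facts}

We use the following results on plane curves and constructible sheaves.

\begin{enumerate}
\item[(F1)] \cite{DH88a}, \cite[Ch.~II]{GLS07}. Versality is an open condition. A versal deformation of a reduced plane curve is, up to a smooth factor, the product of versal deformations of its singular points. In it, the locus with given $\delta$ has codimension $\delta$, and its normalization is smooth and maps to it bijectively. A family with constant $\delta$ over a normal base has a simultaneous normalization.

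\item[(F2)] \cite{AC81}, \cite[\S2]{CH98}. Let $f:C\to\PP^2$ be the normalization of a reduced curve of degree $d$. A deformation $(\dot x,\dot y)$ of $f$ gives a form $\dot x\,dy-\dot y\,dx$ in $H^0(\omega_C\otimes f^*\OO(3))$, a space of dimension $d(d+3)/2-\delta$. This form vanishes on the ramification divisor of $f$. At a general point of any subvariety of $|\OO(d)|$ consisting of reduced curves, this construction is injective on the tangent space.

In particular, maps with ramification of degree $\geq\rho$ have codimension $\geq\min(\rho,3d-1)$ in $\V_{d,g}$. Moreover, suppose that $C$ is connected and that $E$ is an effective divisor whose degree, added to that of the ramification, is less than $3d$. Then $H^1(N_f(-E))=0$. So the space of maps is smooth at $f$, and the jets of $f$ along $E$ can be deformed freely.

\item[(F3)] \cite[Ch.~X]{KS90}. If $\G\in{}^pD^{\geq a}$ and $W$ is a subvariety, then $i_W^!\G$ lies in degrees $\geq a-\dim W$ at a general point of $W$. Restriction to the zero set of $e$ functions lowers $a$ by at most $e$, and so does direct image along a map with fibres of dimension $\leq e$. Nearby cycles preserve the bound satisfied on the nearby fibres.
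\end{enumerate}

\subsection{Marked curves}

The induction in section 6 requires curves with prescribed jets. Fix $s\geq0$ and $n\geq1$, and let $\mathcal{J}$ be the space of $s$-tuples of $n$-jets of maps $(\C,0)\to\PP^2$.

\begin{defin}
For $j\in\mathcal{J}$, a \emph{$j$-marking} of a reduced plane curve consists of distinct points $q_1,\dots,q_s$ of its normalization, with $n$-jets of local coordinates in which the normalization map has jet $j$.

A smooth irreducible locally closed subvariety $\Sigma\subset\mathcal{J}$ is \emph{admissible} if its jets are non-constant and lie in $\C^2$, and the following holds. The order of $x-x(q_i)$ is constant on $\Sigma$ and at most that of $y-y(q_i)$. Each equality $x(q_i)=x(q_{i'})$ holds everywhere or nowhere on $\Sigma$.
\end{defin}

Until section 6 we fix an admissible $\Sigma$, and all constants may depend on it. For a first reading one may take $s=0$, so that $\Sigma$ is a point.

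Let $I$ be a set of $d$ elements and $\Conf_I$ the space of tuples $\lambda=(\lambda_a)_{a\in I}$ of distinct complex numbers, called slopes. Put
$$F_\lambda=\prod_{a\in I}(y-\lambda_ax),\qquad A_\lambda=F_\lambda+\C[x,y]_{<d},\qquad \A_I=\bigsqcup_{\lambda\in\Conf_I}A_\lambda .$$
Thus $\A_I$ is a vector bundle over $\Conf_I$. All its curves are reduced and transversal to the line at infinity. Let $Y(\lambda,j)$ be the disjoint union, over all $\delta$, of the spaces of $j$-marked curves in $A_\lambda$ with that value of $\delta$. These spaces are the fibres of a map
$$\varpi:\mathcal{Y}_I\longrightarrow\Conf_I\times\Sigma .$$

For $t\neq0$ let $tj$ be the image of $j$ under the dilation of $\C^2$ by $t$. Let $\Sh_t$ be the derived direct image, on $\A_I\times\Sigma$, of the constant sheaf of the space of $tj$-marked curves, again taken as a disjoint union over $\delta$. Let $\Sh$ be the complex of nearby cycles of the $\Sh_t$ as $t\to0$. Dilations contract $A_\lambda$ to $F_\lambda$, so
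\begin{equation}\label{stalk}
\text{the restriction of $\Sh$ to the cones $(F_\lambda,j)$ is }R\varpi_*\Q .
\end{equation}

\subsection{A transversality lemma}

The family $A_\lambda$ is not versal. We show that for general $\lambda$ it behaves as if it were; compare \cite{Dam80} for related results on topological triviality.

Let $\B$ be the space of polynomials which are monic of degree $d$ in $y$, with coefficients of degree less than $n_0$ in $x$. Here $n_0$ is large. We work near the cones and consider the curves only over the disc $|x|\leq1$. The family $\B$ is versal, also for coordinate changes that preserve the $n$-jets at the marked points. Let $\Sh_t^{v}$ and $\Sh^{v}$ be the complexes on $\B\times\Sigma$ defined as above. By (F1), they are locally external products of complexes attached to the singular and marked points of the curve.

\begin{lem}\label{transv}
There is a dense Zariski open set $G_I\subset\Conf_I\times\Sigma$ such that, for $(\lambda,j)\in G_I$, the subspace $A_\lambda\times\{j\}$ is non-characteristic for $\Sh^v$ and for all $\Sh^v_t$.
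\end{lem}

\begin{proof}
By dilation it suffices to work near $(F_\lambda,j)$ and $t=0$. The exceptional set is constructible. Indeed, adding general terms of high degree to $F_\lambda$ realizes our germs and their versal deformations in an algebraic family of projective curves with no other singularities. So we only need to show that this set has measure zero.

Given a marked curve, let $u_1,\dots,u_m$ be the distinct numbers which are either branch values of $x$ on the normalization or values $x(q_i)$. Decompose the space of marked curves into pieces $S$ according to the topological type of this marked branched cover. By admissibility, the coordinate jets contribute only a covering and an affine bundle, and we ignore them. Locally, a point of $S$ is then given by $(t,j)$, by the $u_i$, and by a function $y$ on the cover with prescribed jets at the $q_i$. For fixed $t$, the map $S\to\B\times\Sigma$ is finite on each set $\{|\Delta|\geq\varepsilon\}$, where $\Delta=\prod_{i\neq i'}(u_i-u_{i'})$.

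We describe the tangent vectors with $(t,j)$ fixed, allowing at first arbitrary holomorphic coefficients. Such a vector consists of velocities $v_i$ of the $u_i$ and of the variation $\dot y$ at constant $x$. The conditions are that $\dot y+v_i\,dy/dx$ is holomorphic above $u_i$, and that $v_i$ and the $n$-jet of $\dot y$ vanish at marked points. The equation $F$ of the curve varies by $P=-F_y\dot y$. These vectors form a module over $\C[x]$, and $x$ multiplies $v_i$ by $u_i$.

Let $D(x)$ be the product of $\prod_i(x-x(q_i))^{n+1}$ with the Weierstrass polynomial of the discriminant of $F$, and let $M=\deg D$. Every multiple $P$ of $D$ comes from a tangent vector with zero velocities. It follows that for $n_0\geq M$ the piece $S$ is smooth over the space of $(t,j)$. It also follows that its relative tangent space is stable under $P\mapsto xP\bmod D$, $v_i\mapsto u_iv_i$.

Let $\mathcal{E}$ be the set of limits at $(F_\lambda,j)$, as $t\to0$, of covectors $(\xi_\nu,\theta_\nu)$ on $\B\times\Sigma$ with the following property. Their pull-back to $S$ is, modulo $dt$, a combination of the forms
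\begin{equation}\label{logforms}
du_i,\qquad d\log(u_i-u_{i'})
\end{equation}
with coefficients tending to $0$. Take a resolution of the closure of $S$, after ordering the $u_i$, on which $t\Delta=0$ is a normal crossing divisor. There the forms \eqref{logforms} are logarithmic, while covectors pulled back from $\B\times\Sigma$ have no residues.

\emph{Step 1: the covectors to be excluded lie in the sets $\mathcal{E}$.} By duality and additivity we may replace $\Sh_t^v$ by the direct images with proper support of the sheaves $\Q_S$. Such a sheaf is the limit of the direct images of $\Q_{\{|\Delta|>\varepsilon\}}$. So its microsupport consists of limits of covectors which pull back to $a_\nu\, d\log\Delta$ \cite[Prop.~5.4.4, Ex.~V.7]{KS90}. Comparing residues shows that $a_\nu\to0$. Finally, the microsupport of the nearby cycles consists of limits of the microsupports on nearby fibres \cite{Gin86}.

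\emph{Step 2: for almost all $(\lambda,j)$, every $(\xi,\theta)\in\mathcal{E}$ has $\theta=0$, and $\xi$ kills the forms of degree $d$.} The coefficient of $d\log t$ also tends to $0$, again by residues. Hence $(\xi,\theta)$ vanishes in the logarithmic cotangent space of some point of the resolution. It therefore vanishes on the normal crossing stratum through this point. Stratify the preimage of the family of cones $\{(F_\lambda,j)\}$ compatibly with these strata. By Sard's theorem, over almost every $(\lambda,j)$ each stratum submerses onto this family. So $(\xi,\theta)$ vanishes on its tangent space.

\emph{Step 3: multiplication by $x$.} Put $\xi'_\nu(P)=\xi_\nu(xP\bmod D_\nu)$. This operation replaces $du_i$ by $u_i\,du_i$, and $d\log(u_i-u_{i'})$ by $u_i\,d\log(u_i-u_{i'})+du_{i'}$. So $(\xi'_\nu,\theta'_\nu)$ is a sequence of the same kind, for suitable $\theta'_\nu$. The $\theta'_\nu$ are bounded, since otherwise rescaling would give an element $(0,\theta)\neq0$ of $\mathcal{E}$, against Step 2. Thus $P\mapsto\xi(xP\bmod x^M)$ is again the first component of an element of $\mathcal{E}$. Moreover $\xi$ kills the multiples of $x^M$.

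By induction, $\xi$ kills $x^eP$ for all $e\geq0$ and all forms $P$ of degree $d$ in the tangent space of $\B$. These span a complement to $\C[x,y]_{<d}$. So no non-zero element of $\mathcal{E}$ is conormal to $A_\lambda\times\{j\}$.
\end{proof}

We shrink $G_I$ so that it is symmetric, so that $\varpi$ is a fibre bundle over it, and so that these properties also hold for all subsets of the slopes and of the jets. We also require the concurrency relations among lines with slopes $\lambda_a$ to have constant combinatorial type over $G_I$.

\begin{lem}\label{product}
Let $I_0\subset I$ with $(\lambda|_{I_0},j)\in G_{I_0}$. Let $F\in A_\lambda$ be the union of a curve in $A_{\lambda|I_0}$ with lines which create only nodes and which miss the marked points (the origin, if $t=0$). Then $A_\lambda\times\{j\}$ is non-characteristic at $F$.
\end{lem}

\begin{proof}
A covector in the microsupport is a sum of local covectors. Those at the new nodes are multiples of evaluation, so they kill the deformations of $F$ which keep the added lines. If the sum is conormal to $A_\lambda\times\{j\}$, the other components therefore vanish by Lemma \ref{transv}. The remaining ones vanish too, because the nodes of a reduced curve impose independent conditions on $\C[x,y]_{<d}$.
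\end{proof}

Let $Z\subset\A_I\times\Sigma$ be the locus of unions of lines $y=\lambda_ax+c_a$. It is a vector bundle over $\Conf_I\times\Sigma$. The \emph{support} of $z\in Z$ is the set of lines which pass through the origin or through a point of multiplicity at least $3$. For $p\in\C^2$ let $I_p$ be the set of lines through $p$. Suppose that the slopes of the support, together with $j$, lie in the corresponding set $G$. Then Lemma \ref{product} and (F1) give a canonical isomorphism
\begin{equation}\label{fact}
\mathcal{H}^\bullet(\Sh)_z\cong H^\bullet\Big(Y(\lambda|_{I_0},j)\times\prod_{p\neq0,\ |I_p|\geq2}Y(\lambda|_{I_p},\emptyset)\Big).
\end{equation}
The factor of a node has the homotopy type of a point and a disjoint circle. The point corresponds to keeping the node, and the circle to smoothing it.

\subsection{Attaching lines}

Until the end of section 5, fix $j\in\Sigma$ such that every $G_I$ meets $\Conf_I\times\{j\}$. For an ordered set $I=\{1,\dots,d\}$ let
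$$\Omega_I=\{\,|\lambda_1|>M_d,\quad|\lambda_{a+1}|>|\lambda_a|^{M_d},\quad0<\arg\lambda_1<\dots<\arg\lambda_d<1\,\}.$$
If the numbers $M_d$ increase fast enough, then $\Omega_I\times\{j\}\subset G_I$. These sets are contractible, and forgetting slopes maps them to each other. So we may write $Y(I)=Y(\lambda,j)$ and $H_k(I)=H_k(Y(I))$ without specifying $\lambda\in\Omega_I$.

Let $I_0\subset I$, and call a pair in $I$ \emph{allowed} if it is not contained in $I_0$. Move the lines outside $I_0$ away from the origin into general position. Each allowed pair then gives a node. A graph $\Gamma$ on $I$ whose edges are allowed pairs selects a set of nodes to smooth. By \eqref{fact} we obtain a map
$$\Gamma_*:H_k(I_0)\longrightarrow H_k(I).$$
These maps do not depend on the positions of the lines. They are flat in the slopes, and they compose by taking unions of graphs.

\begin{lem}\label{moves}
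The map $\Gamma_*$ depends only on the partition of $I$ into components of $\Gamma$ and on the number of edges in each component.
\end{lem}

\begin{proof}
Take three vertices, at most one of them in $I_0$, and make their lines concurrent away from the origin. The discriminant of an ordinary triple point is irreducible. So if $\Gamma$ contains exactly two sides of this triangle, we may replace them by any two sides without changing $\Gamma_*$.

Consider a component with more than one vertex, and choose in it a vertex $v\notin I_0$. If $u$ is at distance $2$ from $v$, through $w$, replace $wu$ by $vu$. After repeating this, $v$ is joined to every vertex of the component. Now suppose that $ab$ is an edge and $ac$ is an allowed pair which is not an edge, with $a,b,c\neq v$. Replace $va$ by $ac$, and then $ab$ by $va$. The net effect is to move $ab$ to $ac$. The allowed pairs not containing $v$ form a connected graph or an empty one. So the edges away from $v$ can be moved to any positions.
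\end{proof}

\section{A Lefschetz theorem for unions of lines}

Let $W\subset\A_I\times\Sigma$ be an irreducible locally closed analytic set, and let $\delta(W)$ be the value of $\delta$ at its general point. We put
$$c(W)=\codim W-\delta(W).$$
This is non-negative by (F2). For $W\subset Z$ it is the codimension of $W$ in $Z$.

\begin{lem}\label{diaz}
Let $W$ be an irreducible germ, and let $W'$ be an irreducible component of the locus in $W$ where $\delta>\delta(W)$. Then $c(W')\leq c(W)$.
\end{lem}

\begin{proof}
Slice at a general point of $W'$, choose a component and normalize. We get a normal germ $(W,0)$ of dimension $w$ such that $\delta$ is constant on $W^*=W\setminus0$ and jumps by $e>0$ at $0$. We must show that $w\leq e$.

Consider the normalization of a nearby curve inside Milnor balls around the singular points of the central one. Counting Euler characteristics gives $e=\sum(\gamma+\rho-1)$. The sum is over the connected components, $\gamma$ is the genus and $\rho$ is the number of boundary circles. Choose a component with $\gamma+\rho-1>0$.

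Take a general linear coordinate centred at its Milnor ball. The branch values of this coordinate tend to $0$. A root of its inverse is therefore a coordinate $z$ along each boundary circle, and we use it to glue in a disc. We obtain a family of compact curves over $W^*$ with $\rho$ marked points. The discs $|z|<r$ around these points are embedded and disjoint, with $r\to\infty$ as we approach $0$.

If $\rho\geq2$, let $p^\pm$ be two of the marked points and put $h=\gamma$. If $\rho=1$, then $\gamma\geq1$. In this case we pass to a finite covering of $W^*$ and to a family of connected unramified double covers of the curves. We let $p^\pm$ be the two points above the marked one, and put $h=\gamma-1$. In both cases $h+1\leq e$.

Let $\omega$ be the differential with simple poles of residues $\pm1$ at $p^\pm$ and with imaginary periods. The function $\operatorname{Re}\int\omega$ equals $\pm\log|z|+a^\pm+o(1)$ near $p^\pm$. Put $u=a^--a^+$. By Green's formula, $2\pi(u-2\log r)$ is the Dirichlet integral of this function outside the two discs, plus those of its regular parts inside. Hence $u\geq2\log r$, and $u\to\infty$ at $0$. So a high level set of $u$ in a small punctured ball is compact and non-empty.

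The class of $\omega$ lies in the first cohomology of the curve punctured at $p^\pm$; in the second case it lies in the anti-invariant part. In this space the Hodge subspace $F^1$ has codimension $h$. Thus $h$ holomorphic equations define the locus where the flat transport of a given $[\omega]$ stays in $F^1$. On this locus $\omega$ varies holomorphically, so $u$ is the real part of a holomorphic function. It follows that every level set of $u$ contains an analytic germ of dimension $\geq w-h-1$ through each of its points. At a point of a compact level set farthest from $0$, this germ has dimension $0$ by the maximum principle. So $w\leq h+1\leq e$.
\end{proof}

\begin{defin}
A constructible complex $\G$ on an open subset of $\A_I\times\Sigma$ is \emph{deep} if $c(W)\leq5^a-1$ whenever $\mathcal{H}^a(i_W^!\G)$ is non-zero at a general point of $W$.
\end{defin}

\begin{prop}\label{lef}
If $\G$ is deep, then so is $\G|_Z$, extended by zero.
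\end{prop}

\begin{proof}
We split off one line at a time. Near a curve containing a line, consider a smooth disc $\ell$ in a nearby curve, close to a disc in that line. Let $\mu$ be its intersection number with the rest of the curve, and let $Z_\ell$ be the locus where $\ell$ persists as a separate local component. It is enough to show that restriction to each such $Z_\ell$ preserves deep complexes. We argue by induction on $\mu$.

Let $W'\subset Z_\ell$ be irreducible, and work near a general point $F$ of $W'$. If $\ell$ meets the rest of $F$ at several points, then $Z_\ell$ is locally an intersection of such loci with smaller $\mu$, and we are done. So suppose that it does so at a single point $p$. Let the other branches at $p$ have multiplicities $m_i$ and intersection numbers $\mu_i$ with $\ell$, and put $\varrho=\sum(m_i-1)$.

\emph{Step 1.} We claim that
\begin{equation}\label{codim}
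c(W')\geq\mu+\varrho-1 .
\end{equation}
Choose local coordinates in which $p=0$ and $\ell=\{y=0\}$. A tangent vector to $W'$ is the sum of a vector field $\alpha\,\partial_x+\beta(x)\,\partial_y$, with $\alpha$ constant, and of a deformation preserving $p$, $\ell$, the $m_i$ and the $\mu_i$. Its form in (F2) equals $-\beta\,dx$ on $\ell$. On the $i$-th branch it agrees with $\alpha\,dy-\beta\,dx$ to order $m_i+\mu_i-1$.

For fixed $\alpha$ these are $\mu+\varrho$ linear conditions, and we must see that they are independent. On a component of degree $d'$ we have $\sum m_i\leq d'$. We also have $\sum\mu_i\leq d'$, because $\ell$ specializes into a line. Sections of $\omega_C\otimes f^*\OO(3)$ take arbitrary jets along a divisor of degree less than $3d'$. So we can prescribe the jets on the branches lying on this component. If it contains $\ell$, we can at the same time make $\beta$ vanish to the order of the largest of their $\mu_i$. This proves \eqref{codim}.

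\emph{Step 2.} Choose a stratification adapted to $\G$, to $\delta$, to $Z_\ell$ and to $W'$. Then $\G$ is an iterated extension of complexes $Rj_{W*}\mathcal{L}[-a]$, where $W$ is a stratum, $\mathcal{L}$ is a local system and $c(W)\leq5^a-1$. Suppose that $i^!_{W'}\big((Rj_{W*}\mathcal{L})|_{Z_\ell}\big)$ has non-zero cohomology in degree $b\geq0$ at $F$. We will show that
\begin{equation}\label{goal}
c(W')\leq c(W)\ \text{ if }b=0,\qquad c(W')\leq2c(W)+2b+2\ \text{ in general.}
\end{equation}
This gives $c(W')\leq5^{a+b}-1$, as required.

If $b=0$, then $W'$ is the intersection of $Z_\ell$ with a local branch of $\overline{W}$. Starting from this branch, pass repeatedly to a component containing $W'$ of the locus where $\delta$ jumps. We end with a germ on which $\delta=\delta(W')$. On it all branches of $F$ persist, so it lies in $Z_\ell$ and equals $W'$. By Lemma \ref{diaz}, $c$ has not increased.

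\emph{Step 3.} Put $e=\delta(W')-\delta(W)$. If $m$ functions cut out the preimage of $Z_\ell$ in the normalization of $\overline W$, then (F3) gives
\begin{equation}\label{eqs}
b\geq\dim W-\dim W'-m=e+c(W')-c(W)-m .
\end{equation}
We give two values of $m$.

First, write $F=yF'$ near $p$. The locus $Z_\ell$ consists of the nearby equations with a small root $y=\phi(x)$. The linearization of this condition in $\phi$ is multiplication by $F'(x,0)$, which is injective with cokernel of dimension $\mu$. So we can take $m=\mu$. Together with \eqref{codim} this gives
$$e+\varrho\leq b+c(W)+1 .$$

Second, project to a disc by a general linear function at $p$. By the Riemann--Hurwitz formula, the normalizations of the curves of $W$ have at most $2e+\varrho$ branch points near $p$. So the normalization of $\overline W$ maps to a Hurwitz space of covers of the disc, normalized over the colliding branch divisors, of dimension at most $2e+\varrho$. A point of this space determines the monodromy of the limit cover. In particular it determines whether the sheet $\ell$ splits off. Thus $Z_\ell$ is the preimage of an analytic subset, and we can take $m=2e+\varrho+1$. Now \eqref{eqs} gives $c(W')\leq b+c(W)+1+e+\varrho$, and \eqref{goal} follows.
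\end{proof}

We apply this to $\Sh$. By (F1), the space of marked curves with given $\delta$ is locally cut out in a manifold by the expected number of equations. Its fibres over $\A_I\times\Sigma$ have bounded dimension. By (F3) the corresponding summand of $\Sh$ lies in ${}^pD^{\geq\dim(\A_I\times\Sigma)-\delta-C}$, with $C$ independent of $I$ and $\delta$. Hence $i_W^!\Sh$ lies in degrees $\geq c(W)-C$. So $\Sh[-C]$ is deep, and so is its restriction to $Z$.

\begin{rk}\label{hzero}
For $s=0$ we can take $C=0$. Then $\mathcal{H}^0(\Sh|_Z)$ has no sections supported on proper subvarieties of $Z$. This means that $H_0(I)$ is spanned by the images of the maps $\Gamma_*:H_0(\emptyset)\to H_0(I)$.
\end{rk}

A \emph{wall} in $Z$ is a locus where one line passes through the origin or three lines are concurrent. A \emph{flat} is an intersection of walls, and its support is that of its general point. In each fibre of $Z$, a flat of codimension $c$ has support of size at most $3c$.

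\begin{prop}\label{flats}
For every $k$ there is an $s_0$, independent of $I$, with the following property. Suppose that $(\lambda|_E,j')\in G_E$ for all $E\subset I$ with $|E|\leq s_0$. Then, over a small ball around $(\lambda,j')$, the complex $\Sh|_Z$ is an iterated extension of complexes in degrees $>k$ and of shifted constant sheaves on flats with support of size $\leq s_0$.
\end{prop}

\begin{proof}
Put $c_0=5^{k+C+1}$ and $s_0=3(c_0+2k+2)$. By Proposition \ref{lef}, the local cohomology of $\Sh|_Z$ along any subset of codimension $\geq c_0$ lies in degrees $>k+1$. Let $\iota:Z^\circ\to Z$ be the inclusion of the points with support of size $\leq s_0$. We may then replace $\Sh|_Z$ by $R\iota_*(\Sh|_{Z^\circ})$.

By \eqref{fact}, the cohomology sheaves of $\Sh|_{Z^\circ}$ are constant on the open stratum $\Phi^\circ$ of each flat $\Phi$. So $\Sh|_{Z^\circ}$ is built from constant sheaves on flats. Hence $i^!_{\Phi^\circ}(\Sh|_Z)$ is an iterated extension of shifted constant sheaves. It lies in degrees $\geq0$, and in degrees $>k$ if $\codim\Phi\geq c_0$.

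The complex $\Sh|_{Z^\circ}$ is an iterated extension of the direct images of these costalks. By Brieskorn's lemma, the $e$-th direct image of $\Q_{\Phi^\circ}$ is a sum of constant sheaves on flats of codimension $e$ in $\Phi$. So, up to complexes in degrees $>k$, only sheaves $\Q_{\Phi'}[-a]$ with $a\geq0$ and $\codim\Phi'\leq c_0+k$ occur. Such a flat is smooth, and $\Phi'\setminus Z^\circ$ has codimension at least $k+2$ in it. So $\Q_{\Phi'}\to R\iota_*\iota^*\Q_{\Phi'}$ has its cone in degrees $>k$.
\end{proof}

Restricting to the zero section and using \eqref{stalk}, we obtain:

\begin{cor}\label{const}
For $i<k$, the sheaf $R^i\varpi_*\Q$ is locally constant on the open subset of $\Conf_I\times\Sigma$ described in Proposition \ref{flats}.
\end{cor}

\section{Finite generation}

\subsection{Two categories of graphs}

Let $\Cat$ be the following category. Its objects are finite ordered sets. A morphism $I_0\to I$ is an increasing injection together with a graph of allowed pairs. Two graphs are identified if they have the same components, with the same numbers of edges. By Lemma \ref{moves}, each $H_k$ is a $\Cat$-module, that is, a functor from $\Cat$ to vector spaces.

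Let $\Cat_0\subset\Cat$ consist of the morphisms all of whose components meet $I_0$. A \emph{free} module is a finite sum of modules $\Q[\operatorname{Hom}(I_0,-)]$.

\begin{lem}\label{noeth}
Submodules of finitely generated $\Cat_0$-modules are finitely generated.
\end{lem}

\begin{proof}
It suffices to treat $\Q[\operatorname{Hom}(I_0,-)]$. A morphism $m:I_0\to I$ is determined by three data. The first is its \emph{type}, the partition it induces on $I_0$. The second is a word indexed by $I$, which records for each vertex either its name in $I_0$ or its component. The third consists of two non-negative integers for each component $B$: the first Betti number $g_B$, and the number $\delta_B$ of allowed pairs in $B$ which are not edges.

Order the morphisms with a given target first by the number of components, then by a fixed order on types, then lexicographically by the word, and then lexicographically by the $g_B$.

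Write $m\preceq m'$ if the following conditions hold. The types agree. The word of $m$ is a subword of that of $m'$ containing the first occurrence of each letter. Finally, $g_B\leq g'_B$ and $\delta_B\leq\delta'_B$ for all $B$. By the lemmas of Higman and Dickson this is a well-quasi-order.

Suppose that $m\preceq m'$. Join each inserted vertex to the first occurrence of its letter, and add $g'_B-g_B$ further new edges inside each component of $m'$. There is room for them since $\delta_B\leq\delta_B'$. This gives a morphism $\phi$ with $\phi m=m'$.

We check that $m_1<m$ implies $\phi m_1<\phi m$. The only case to consider is that where $m_1$ has the type of $m$ and $\phi$ merges none of its components. Each inserted vertex then takes the component of an earlier vertex. So the first difference between the two words is unchanged. If the words agree, the $g_B$ increase by the same amounts.

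Hence the leading terms of a submodule are closed upwards under $\preceq$. Elements whose leading terms are the finitely many minimal ones generate the submodule.
\end{proof}

Let $M$ be a $\Cat$-module and $E\subset I$. Define a complex $K(M;I,E)$ by
$$K_p=\bigoplus_{J\subset E,\ |J|=p}M(I\setminus J)\otimes\Q[\text{graphs on $I$ all of whose edges meet $J$}].$$
The differential is the alternating sum over $a\in J$ of the maps which remove $a$ from $J$ and let the edges from $a$ to $I\setminus J$ act on $M$. We call $M$ \emph{regular} if, for each $p$, we have $H_p(K(M;I,E))=0$ whenever $|E|$ is large enough.

\begin{lem}\label{regular}
A $\Cat$-module with a resolution by free modules is regular.
\end{lem}

\begin{proof}
The complex $K$ is exact in $M$, so we may take $M=\Q[\operatorname{Hom}(I_0,-)]$. It splits according to the injection $I_0\subset I$, which we fix. We may assume that $E$ misses $I_0$.

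List the vertices with $I_0$ last, and order pairs lexicographically. Order graphs lexicographically by their characteristic functions. Call a graph \emph{normal} if it is the largest in its class. This means that the edges in each component are an initial segment of its allowed pairs.

If $\Gamma$ is normal, so is its restriction to any set $I_0\cup X$. Conversely, suppose that these restrictions are normal for $|X|\leq6$. A normal component has a vertex joined to all the others. So no two vertices of $\Gamma$ are at distance $3$. An edge and a smaller allowed pair in the same component then lie in a connected set of at most $6$ vertices. Hence the smaller pair is an edge, and $\Gamma$ is normal. So the minimal sets $X$ with non-normal restriction have at most $6$ elements. We call them the obstructions of $\Gamma$.

A basis of $K$ is given by the pairs $(J,\Gamma)$, where $\Gamma$ is a graph on $I$ and $J\subset E$ meets every obstruction of $\Gamma$. The differential keeps $\Gamma$ or makes it larger. So it suffices to treat the associated graded complex for a fixed $\Gamma$.

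Consider the minimal sets which meet all obstructions and have size at most $p+1$. There are at most $6^{p+1}$ of them. If $|E|>(p+1)6^{p+1}$, some $v\in E$ lies in none of them. Adding $v$ to $J$ is then a contraction in degrees $\leq p$.
\end{proof}

\subsection{The homology modules}

A curve is the union of its irreducible components. So $Y(I)$ is a disjoint union of products of spaces of irreducible curves, indexed by the partitions of $I$ and the distributions of the marked points. By the K\"unneth formula, $H_k(I)$ is spanned by products of classes on these factors. Let $N_k(I)\subset H_k(I)$ be spanned by the products in which every factor has positive degree or carries a marked point. The maps $\Gamma_*$ are compatible with products of factors that $\Gamma$ does not connect. Hence $N_k$ is a $\Cat_0$-module.

By Remark \ref{hzero} and Lemma \ref{moves}, the unmarked $H_0$ is a quotient of $\Q[\operatorname{Hom}_{\Cat}(\emptyset,-)]$. It is equal to it, since the partition and the genera are locally constant. Every morphism of $\Cat$ is uniquely the disjoint union of a morphism of $\Cat_0$ and a morphism from $\emptyset$. So induction from $\Cat_0$ to $\Cat$ is the exact functor
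$$(\Ind N)(I)=\bigoplus_{I_1\subset I}N(I_1)\otimes\Q[\operatorname{Hom}_{\Cat}(\emptyset,I\setminus I_1)].$$
It preserves free modules, and $H_k=\Ind N_k$.

\begin{prop}\label{fg}
For every $k$, the $\Cat_0$-module $N_k$ is finitely generated.
\end{prop}

\begin{proof}
We first find a real orthant in $Z$ which meets the walls only along faces. For $a<b<e$, the three corresponding lines are concurrent when
$$c_a(\lambda_e-\lambda_b)-c_b(\lambda_e-\lambda_a)+c_e(\lambda_b-\lambda_a)=0 .$$
Put $c_a=t_a\exp(ia\eta)$ with $t_a\geq0$. Take $\eta>0$ much smaller than the gaps between the arguments of the slopes, and take the moduli of the slopes very far apart. Divide the equation by $\lambda_e\exp(i(a+b)\eta/2)$. The coefficients of $t_a,t_b,t_e$ then all have negative imaginary part. So the equation forces $t_a=t_b=t_e=0$. Thus a flat meets the orthant $O=\{t_a\geq0\}$ in the face where the coordinates of its support vanish.

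The constant sheaf on a face of positive dimension has no local cohomology at the vertex. By Proposition \ref{flats}, therefore,
\begin{equation}\label{cube}
H^i_{\{0\}}(O;\Sh|_O)=0\qquad\text{for }i\leq k\text{ and }|I|>s_0 .
\end{equation}
On the open face where exactly the coordinates in $J$ are positive, the arrangement is a cone on $I\setminus J$ together with nodes. By \eqref{fact}, the dual of the local cohomology in \eqref{cube} is computed by a spectral sequence with
$$E^1_{p,l}=\bigoplus_{|J|=p}H_l\Big(Y(I\setminus J)\times\prod_{\text{pairs meeting }J}(\mathrm{pt}\sqcup S^1)\Big).$$

We now argue by induction on $k$. For $l<k$, the module $N_l$ has a free resolution by Lemma \ref{noeth}. So $H_l$ is regular by Lemma \ref{regular}.

For $l\leq k$, filter the row $E^1_{\bullet,l}$ by the set $\Theta$ of pairs which carry the fundamental class of $S^1$. The subcomplex with $\Theta=\emptyset$ is $K(H_l;I,I)$. For $\Theta\neq\emptyset$, let $X$ be the set of its at most $2l$ vertices, and filter further by $J_0=J\cap X$. The graded pieces are sums of complexes $K(H_{l-|\Theta|};I\setminus J_0,I\setminus X)$, shifted up by $|J_0|$. For large $I$ they are acyclic in degrees $\leq k+1$.

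It follows that, for large $I$, we have $E^2_{p,l}=0$ for $l<k$ and $p\leq k+1$, and also $E^2_{0,k}=H_0(K(H_k;I,I))$. By \eqref{cube} this last group vanishes. So $H_k=\Ind N_k$ is generated on sets of bounded size, and the same then holds for $N_k$. Each $N_k(I)$ has finite dimension, and the proposition follows.
\end{proof}

\section{Curves through fixed points of a line}

Let $Y_g(I)\subset Y(I)$ be the space of irreducible curves of genus $g$, and let $\Mod_{g,m}$ be the mapping class group of a surface of genus $g$ with $m$ boundary circles. The function $1/x$ gives a tangent vector at each point at infinity, and the coordinates give one at each marked point. So there is a classifying map
$$Y_g(I)\longrightarrow B\Mod_{g,d+s}.$$
The morphisms of $\Cat_0$ preserve irreducibility, and they cover the maps given by gluing a fixed surface to the boundary. By the theorems of Harer and Madsen--Weiss, Proposition \ref{intro-fixed} is the case $s=0$ of the following statement.

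\begin{prop}\label{fixed}
For every $k$ there is an $N$ such that the classifying map is an isomorphism on $H_k$ whenever $g\geq N$ and $\delta\geq N$.
\end{prop}

We begin with the range where the Riemann--Roch theorem applies.

\begin{lem}\label{low}
For fixed $g$ and $k$, the classifying map is an isomorphism on $H_k$ when $d$ is large.
\end{lem}

\begin{proof}
Let $\mathcal{M}$ be the moduli space of curves $C$ of genus $g$ with distinct points $p_a$ $(a\in I)$ and $q_i$, and with coordinate jets at the $q_i$. Let $T$ be the vector bundle $\bigoplus T_{p_a}C$ on it, and let $T^\circ$ be the locus where all components $v_a$ are non-zero. Then $T^\circ\simeq B\Mod_{g,d+s}$.

Put $Q=(n+1)\sum q_i$. We look for functions $x,y$ with principal parts $v_a,\lambda_av_a$ and with jets $j$. They exist exactly when the natural linear map $T\to H^1(\OO_C(-Q))^2$ sends $v$ to the element determined by $j$. The resulting map is birational because the slopes are distinct. So $Y_g(I)$ is this locus in $T^\circ$, up to translations if $s=0$. By Lemma \ref{transv} it is a manifold of codimension $2h$, where $h=h^0(\omega_C(Q))$.

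Call a point of $\mathcal{M}$ bad if the linear map fails to be onto after some $k+2$ of the $v_a$ are set to zero. At a bad point there is a non-zero pair $\omega,\omega'\in H^0(\omega_C(Q))$ such that $\omega+\lambda_a\omega'$ vanishes at $p_a$ for all other $a$. This differential is zero for at most one $a$. So the bad locus has codimension at least $d-k-2-2h$. Its preimage in $Y_g(I)$ has codimension at least $d-k-2-4h$. For large $d$ we may remove both.

Over the rest, our locus is the intersection of $T^\circ$ with an affine subbundle of $T$, transversal to every intersection of at most $k+2$ coordinate hyperplanes. The Gysin spectral sequences for the complements of these hyperplanes in the two bundles therefore agree in total degrees $\leq k+1$.
\end{proof}

The next lemma lets us change the sheets to which new lines are attached.

\begin{lem}\label{transit}
Let $\xi\in H_k(Y_g(I_0))$ and $\emptyset\neq\alpha\subset\beta\subsetneq I_0$. There are subsets $\alpha_1,\dots,\alpha_r\subset I_0$, with $|\alpha_i|=|\alpha|$ and $\alpha_i\not\subset\beta$, with the following property. Let $T=\{1,\dots,r\}$, extend the order of $I_0$ to $I_0\sqcup T$ in any way, and fix any graph on $T$. For $S\subset T$, extend this graph to $\Gamma_S$ by joining $i$ to $\alpha_i$ if $i\in S$, and to $\alpha$ otherwise. Then
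$$\sum_{S\subset T}(-1)^{|S|}(\Gamma_S)_*\xi=0 .$$
\end{lem}

\begin{proof}
Choose very general slopes in $\Omega_{I_0}$, and represent $\xi$ by a family of curves $C_p$ over a compact polyhedron $P$. Fix another slope $\lambda_0$, and let $L_c$ be the line $y=\lambda_0x+c$.

For an open set $U\subset P$ and a finite set $T$, let $X_T(U)$ be the space of the following data: a point $p\in U$; distinct numbers $c_i$ $(i\in T)$ such that $L_{c_i}$ is transversal to $C_p$ and misses the marked points; and a subset of $L_{c_i}\cap C_p$ of size $|\alpha|$ for each $i$. For $\operatorname{Re}c\gg0$ the points of $L_c\cap C_p$ are labelled by $I_0$. So adding a new line $i$ far to the right, with subset $\alpha'\subset I_0$, defines an operator $\sigma^i_{\alpha'}$ on homology. Operators with different labels $i$ commute.

Say that $\alpha'\sim\alpha''$ over $U$ if every class in $H_\bullet(X_T(U'))$, for any $T$ and any open $U'\subset U$, is killed by a long enough product of operators $\sigma^i_{\alpha'}-\sigma^i_{\alpha''}$. Expanding products shows that this is an equivalence relation.

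\emph{Step 1.} Let $\gamma$ be an embedded arc in the $c$-plane with both ends far to the right. Suppose that its lines are transversal to $C_p$ and miss the marked points for all $p\in U$, and that it transports $\alpha'$ to $\alpha''$. We claim that $\alpha'\sim\alpha''$ over $U$.

Take disjoint parallel copies $\gamma_1,\dots,\gamma_m$ of $\gamma$, with $m=|T|+1$ and with ends beyond the support of the given class. The open sets $O_i$ where no old line lies on $\gamma_i$ cover $X_T(U')$. Add new lines $1,\dots,m$, and allow the $i$-th to move along $\gamma_i$ over $O_i$, keeping it at an end of $\gamma_i$ elsewhere. The new lines never collide.

Over $O_i$, the two maps $\sigma^i_{\alpha'}$ and $\sigma^i_{\alpha''}$ are fibrewise homotopic. By excision, their difference sends a class coming from $O_1\cup\dots\cup O_i$ to one coming from $O_1\cup\dots\cup O_{i-1}$. So the product of the $m$ differences kills the class.

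\emph{Step 2.} Each $C_p$ is irreducible, so the monodromy of the points $L_c\cap C_p$ is transitive. It is generated by arcs as in Step 1. Hence $P$ has a finite cover by open sets $U_\nu$ such that $\alpha\sim\alpha_\nu$ over $U_\nu$ for some $\alpha_\nu\not\subset\beta$. Apply excision in the same way to this cover. We find that $\xi\in H_k(X_\emptyset(P))$ is killed by a product $\prod_{i\in T}(\sigma^i_\alpha-\sigma^i_{\alpha_i})$ with $\alpha_i\not\subset\beta$.

\emph{Step 3.} This relation holds in a compact subset of $X_T(P)$. Change the slope of the $i$-th line to $\lambda_0+\varepsilon_i$, with general $|\varepsilon_1|\ll\dots\ll|\varepsilon_r|\ll1$. On that compact set the new lines now meet each other at distinct points, far from the $C_p$. So they create only nodes. By Lemma \ref{product} these nodes can be smoothed independently.

Smooth the nodes in the chosen subsets and those given by the graph on $T$. The smoothing parameters lie in trivial line bundles, because $dx$ trivializes the tangent lines of the new lines and $dc$ those of $C_p$ at the points of intersection. So we obtain a map from the compact set to $Y(I_0\sqcup T)$. It carries our relation to the one in the statement.

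Finally, the maps $(\Gamma_S)_*$ are flat in the slopes. The slopes in $G_{I_0\sqcup T}$ which restrict to $\Omega_{I_0}$ form a connected set. So the relation holds on $\Omega_{I_0\sqcup T}$ for every order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fixed}]
For $k=s=0$ this is the description of $H_0$ in section 4, so assume $k+s>0$. Note that a morphism of $\Cat_0$ leads from irreducible curves with invariants $(g_1,\delta_1)$ to those with invariants $(g,\delta)$ whenever $g\geq g_1$ and $\delta\geq\delta_1$. Indeed, attach each new line at one point and smooth $g-g_1$ more nodes. Choose $g_1$ in Harer's stable range, and then $d_1$ as in Lemma \ref{low}. It follows that the classifying map is onto on $H_k$ for large $g$ and $\delta$.

The kernels of the classifying maps form a submodule of $N_k$. By Proposition \ref{fg} and Lemma \ref{noeth}, it has finitely many generators $\xi\in H_k(Y_{g_0}(I_0))$. Fix one of them. We show that $\phi_*\xi=0$ for every morphism $\phi:I_0\to I$ of $\Cat_0$ whose resulting $g$ and $\delta$ are large. We use induction on the number of components of $\phi$.

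Suppose that $\phi$ is connected. Put $g_1=g_0+|I_0|-1$, and take $d_1>|I_0|$ as in Lemma \ref{low} for $g_1$. Choose $I_0\subset I_1\subset I$ with $|I_1|=d_1$. Let $\psi:I_0\to I_1$ join one new vertex to all the other vertices. It leads to genus $g_1$, so $\psi_*\xi=0$. A connected morphism is determined by its number of edges. So by the first paragraph $\phi$ factors through $\psi$, and $\phi_*\xi=0$.

Suppose that $\phi$ has several components. Since $g$ is large, some component $B$ has a large first Betti number. Put $\beta=B\cap I_0$ and choose $a\in\beta$. We may represent $\phi$ by a graph in which a new vertex $v$ is joined to all the rest of $B$, and in which many other new vertices are joined to $a$. Many of these have the same set $\alpha\subset\beta$ of neighbours in $I_0$. Take $r$ of them as the set $T$ of Lemma \ref{transit}.

The lemma expresses $\phi_*\xi$ as a combination of classes $\phi'_*\xi$, where $\phi'$ has as many edges as $\phi$ and joins some vertex of $T$ to a vertex outside $B$. In $\phi'$ the set $B$ is still connected through $v$. So $\phi'$ has fewer components, and the same $g$ and $\delta$. This completes the induction.
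\end{proof}

\section{Stratification by contact with a line}

\subsection{Spaces of principal parts}

Let $\N$ be the moduli stack of the following data: a curve $C$ of genus $g$; points $q_1,\dots,q_s$ with coordinate jets; an effective divisor $D$ of degree $d'$ on $C\setminus\{q_i\}$; and two sections of $\OO(D)|_D$ without common zeros. Define classes $\kappa_{a,b}$ on $\N$ using $D$ in place of $f^*h$.

\begin{lem}\label{model}
The map $R\to H^\bullet(\N)$ is an isomorphism in degrees $\leq k$ when $g$ and $d'$ are large.
\end{lem}

\begin{proof}
We work in degrees bounded in terms of $k$. Let $\mathcal{X}^m$ be the $m$-th fibre power of the universal punctured curve $C\setminus\{q_i\}$, and stratify it by diagonals. By \cite{Har85}, \cite{Loo96} and \cite{MW07}, each stratum has polynomial cohomology on the $\kappa$ classes and on one $\psi$ class for each block of coinciding points. So $H^\bullet(\mathcal{X}^m)$ is free over $\Q[\kappa_1,\kappa_2,\dots]$ on the classes of the diagonals multiplied by monomials in these $\psi$ classes.

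Take invariants under the symmetric group. The space of divisors $D$ then has polynomial cohomology on all the $\kappa_{a,b}$ with $a,b\geq0$ and $a+b\geq2$. Indeed, for $b\geq1$ the class $\kappa_{a,b}$ is $b!$ times the sum of $\psi^a$ over the $b$-fold diagonals, plus terms on diagonals of fewer points. Call this ring $\widetilde R$.

The stack $\N$ is open in the vector bundle $\mathcal{P}$ with fibre $H^0(\OO(D)|_D)^2$. We resolve its complement by Vassiliev's method. Let $\mathcal{P}_m$ be the space of points of $\mathcal{P}$ with an ordered subdivisor of $D$ of degree $m$ on which both sections vanish. It is smooth, and finite over $\mathcal{P}$ with image of codimension $2m$. The alternating parts of the direct images of the sheaves $\Q_{\mathcal{P}_m}$ resolve the extension by zero of $\Q_\N$. Dually, there is a spectral sequence from the groups $H^{\bullet-3m}(\mathcal{P}_m)^{\mathrm{sgn}}$ to $H^\bullet(\N)$.

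Diagonals among the $m$ chosen points do not contribute to the alternating part. So these groups are $\widetilde R\otimes\bigwedge^m\Q[\psi,h]$, where $h$ is the class of $\OO(D)$ at a chosen point. The locus $\mathcal{P}_1$ has class $h^3$ in the universal curve over $\mathcal{P}$. Hence the first differential is the Koszul differential $\psi^ah^b\mapsto\kappa_{a,b+3}$. These elements are distinct polynomial generators of $\widetilde R$, so the homology is the quotient $R$.
\end{proof}

\subsection{Proof of the main theorem}

For any smooth locally closed $\Sigma\subset\mathcal{J}$, let $\V^\Sigma$ be the space of curves in $\V_{d,g}$ with a $j$-marking for some $j\in\Sigma$. Call a map \emph{$k$-connected} if it is bijective on cohomology in degrees $\leq k$ and injective in degree $k+1$. We will prove the following statement, whose case $s=0$ is Theorem \ref{main}.

\begin{itemize}
\item[$P(k)$:] For all $s,n,\Sigma$, the map $H^\bullet(\Sigma)\otimes R\to H^\bullet(\V^\Sigma)$ is $k$-connected when $g$ and $\delta$ are large.
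\end{itemize}

This map comes from a map of $\V^\Sigma$ to the product of $\Sigma$ with Eilenberg--MacLane spaces. We may always increase $n$, since this replaces $\Sigma$ and $\V^\Sigma$ by affine bundles over them.

Suppose that the jets in $\Sigma$ have constant contact orders $\leq n$ with a line $L$, which we take as the line at infinity. Let $D$ be the part of $f^*L$ away from the marked points. Taking the principal parts of $x$ and $y$ along $D$ gives a map
\begin{equation}\label{compare}
\V^\Sigma\longrightarrow\Sigma\times\N
\end{equation}
which preserves the classes $\kappa_{a,b}$. By Lemma \ref{model}, $P(k)$ for $\Sigma$ says that this map is $k$-connected. We prove at the same time:

\begin{itemize}
\item[$P'(k)$:] For all such $\Sigma$ and $L$, the restriction of \eqref{compare} to the locus where $D$ is reduced is $k$-connected when $g$ and $\delta$ are large.
\end{itemize}

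\begin{proof}[Proof of Theorem \ref{main}]
Both statements are empty for $k=-2$. Assume $P(k-1)$ and $P'(k-1)$.

By (F1), $\V^\Sigma$ is locally cut out in a manifold by the expected number of equations. By (F2) and (F3), we may therefore discard the maps whose ramification exceeds a large constant without changing the cohomology in our range. For large $d$, (F2) then shows that $\V^\Sigma$ is smooth, and that the jets at the marked points and along $2D$ move freely. So our maps are transversal to all the strata used below.

We use the following consequence of the Gysin sequence. Suppose that a map transversal to a stratification is $(k-1)$-connected over every stratum of codimension between $1$ and $k+1$. Then it is $k$-connected if and only if it is so over the open stratum. In each application, only finitely many varieties $\Sigma'$ occur, and they do not depend on $d$ and $g$.

\emph{Step 1: for given $\Sigma$ and $L$, the statements $P(k)$ and $P'(k)$ are equivalent.} Stratify $\N$ by the multiplicities of $D$. On a stratum, mark the multiple points and choose coordinate jets at them. We obtain, up to homotopy, the map in $P'(k-1)$ for a new variety $\Sigma'$. This map is $(k-1)$-connected. It remains so after dividing both sides by the group of these choices. Now apply the Gysin sequence.

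It thus remains to prove $P(k)$. By $P(k-1)$ and the Gysin sequence, we may replace $\Sigma$ by a dense open subset of one of its components. Increase $n$ and choose general coordinates $(x,y)$. We may then assume that $\Sigma$ is admissible. By Step 1 it suffices to prove $P'(k)$ for this $\Sigma$ and the line at infinity.

\emph{Step 2: general slopes.} Order the points of $D$. Their slopes give maps from both sides of \eqref{compare} to $X=\Sigma\times(\PP^1)^d$. Take $s_0$ as in Proposition \ref{flats} for $k+3$. Let $X^\circ\subset X$ be the open set where all slopes are finite and $(\lambda|_E,j)\in G_E$ for $|E|\leq s_0$.

Over $X^\circ$, the right side is a bundle with fibre $B\Mod_{g,d+s}$. By Corollary \ref{const}, the direct images from the left side are also locally constant in degrees $\leq k+2$. By Proposition \ref{fixed}, the two agree in these degrees at one point, when $g$ and $\delta$ are large. The set $X^\circ$ is connected, so they agree everywhere. By the Leray spectral sequence, \eqref{compare} is $k$-connected over $X^\circ$. It remains so after taking invariants under $\mathfrak{S}_d$.

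\emph{Step 3: special slopes.} Consider the smallest family of closed subsets of $X$ which contains $X$ and the irreducible components of $X\setminus X^\circ$, and which is closed under taking components of intersections. By induction on $c$, each member of codimension $c$ is pulled back from a bounded number of the factors $\PP^1$ and from $\Sigma$. Up to permutation of the factors, there is a finite list of these members which does not depend on $d$.

Every point of $X$ lies in a smallest member. So the extension by zero of $\Q_{X^\circ}$ has a resolution with one term $\Q_{W_m}$, in degree $m$, for each chain
$$X=W_0\supsetneq W_1\supsetneq\dots\supsetneq W_m .$$
Dually, on either side of \eqref{compare}, the cohomology over $X^\circ$ is assembled from the cohomology over $X$ and from the local cohomology along the $W_m$, with degrees lowered by $m$.

Take $\mathfrak{S}_d$-invariants, and consider a chain with $m\geq1$. Decompose $W_m$ into smooth strata pulled back from the same factors. A stratum of codimension $c\geq m$ contributes its cohomology with degrees raised by $2c-m\geq c\geq1$. If $c\geq k+2$, the comparison map on this contribution is trivially $k$-connected.

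Otherwise the chain involves a bounded set of points of $D$, and its stabilizer contains all permutations of the remaining points. Mark the points of this bounded set. As in Step 1, $P'(k-1)$ shows that the comparison map over the stratum is $(k-1)$-connected. So after the shift it is $k$-connected.

Combined with Step 2, this proves $P'(k)$ for $\Sigma$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{segal}]
By Cohen and Madsen \cite{CM11}, the rational cohomology of $\operatorname{Map}_d(S_g,\PP^2)/\!\!/\operatorname{Diff}^+(S_g)$ is freely generated by the classes $\kappa_{a,b}$ in a range growing with $g$, independently of $d$. So Theorem \ref{main} gives the result for large $g$.

For each of the finitely many remaining genera, $d$ is large when $\delta$ is. The moduli stack of all holomorphic maps of degree $d$ is then smooth. It has the rational cohomology of the topological one in degrees $\leq k$, by \cite{Seg79} and \cite{Aya08}. The multiple covers have codimension growing with $d$, so they can be removed.
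\end{proof}

\end{document}
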